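\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\bM}{\mathbf M}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\Cr}{\operatorname{Cr}}

\begin{document}
\title[Hyperbolicity for multicritical circle maps]{Hyperbolicity of renormalization and universality for multicritical circle maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study renormalization of analytic circle homeomorphisms with $N$ critical points whose exponents are arbitrary real numbers greater than $1$. For bounded combinatorics we prove that renormalization has a hyperbolic horseshoe with exactly $N$ unstable directions. We deduce universal scaling laws in $N$-parameter families, with constants that depend analytically on the exponents.
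\end{abstract}
\maketitle

\section{Introduction}

In a family of circle homeomorphisms with one critical point, the parameter intervals that approximate a quadratic irrational rotation number shrink at a rate independent of the family. This phenomenon was studied in \cite{FKS,ORSS}. Lanford \cite{La} proposed to explain it by a hyperbolic renormalization horseshoe with one unstable direction. For analytic maps with an odd integer exponent his picture was confirmed by Yampolsky \cite{Y1,Y2}, following work of de Faria and de Melo \cite{FM}. This paper treats the corresponding problem for several critical points.

Put $q_a(x)=x|x|^{a-1}$. An \emph{analytic multicritical circle map} with exponents $\alpha=(\alpha_0,\dots,\alpha_{N-1})\in(1,\infty)^N$ is an orientation-preserving homeomorphism $f$ of $\TT=\RR/\ZZ$ which is a local analytic diffeomorphism except at $N$ points $c_i$, near which
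\[
f=\omega_i\circ q_{\alpha_i}\circ z_i,\qquad z_i(c_i)=0.
\]
Here $z_i$ and $\omega_i$ are increasing analytic diffeomorphisms, and we call $z_i$ the \emph{normal chart}. Suppose the rotation number $\rho$ is irrational. Let $\mu$ be the invariant probability measure, and let $\dist_\mu$ be the distance it defines. The $N$ numbers $\rho,\mu[c_0,c_1],\dots,\mu[c_0,c_{N-1}]$ form the \emph{signature} of $f$. The map is of \emph{bounded type} if for some $c>0$,
\begin{equation}\label{dioph}
\dist_\mu(f^kc_i,c_j)\ge \frac c{k+1}\qquad\text{whenever }k\ge0,\ (i,k)\ne(j,0).
\end{equation}
For instance, this holds if $\rho$ is a quadratic irrational and $\mu[c_0,c_i]=i/N$.

For an example, let $P_a$ be the circle homeomorphism given on $(-1,1)$ by $\tan(\pi P_a(x)/2)=q_a(\tan(\pi x/2))$. Its only critical point in $\TT$ is $0$. We call
\[
f_t=(P_{\alpha_{N-1}}+t_{N-1})\circ\dots\circ(P_{\alpha_0}+t_0),\qquad t\in\RR^N,
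\]
the \emph{standard family}.

Renormalization expands all $N$ coordinates of the signature, so one expects a hyperbolic horseshoe with $N$ unstable directions. For two cubic critical points, this was proved by Yampolsky \cite{Y3} for periodic combinatorics and by Estevez and Yampolsky \cite{EY} for bounded combinatorics. For any number of critical points with odd integer exponents, Gorbovickis and Yampolsky \cite{GY2} proved that renormalization contracts signature classes of bounded type; the complex bounds for such maps are due to \cite{ESY}. Contraction within these classes neither excludes neutral directions nor counts the unstable ones. To our knowledge, hyperbolicity has remained open for $N\ge3$, even with cubic critical points, and for $N=2$ with general exponents. Hyperbolicity for maps with several breaks is studied in \cite{GGY}.

We solve the problem for bounded combinatorics, for every $N$ and all exponents. Unbounded combinatorics is not treated.

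The renormalization $R$ acts on \emph{pairs}, defined in \S\ref{sec:prelim}. These are return maps recorded together with their factorization into power maps and diffeomorphisms. Circle maps give rise to \emph{commuting} pairs. The combinatorics of an orbit of $R$ is a sequence of symbols, its \emph{code}, and $\Sigma_B$ denotes the compact shift space of two-sided codes of type bounded by $B$. Fix $N$, $B$ and a compact cube $A\subset(1,\infty)^N$ containing $(3,\dots,3)$.

\begin{theorem}[{\bf Renormalization hyperbolicity}]\label{main1}
There are an integer $m$, analytic Banach manifolds $\bM^\alpha$ of pairs, $\alpha\in A$, and compact $R$-invariant sets $\Lambda^\alpha\subset\bM^\alpha$ with the following properties. The set $\Lambda^\alpha$ attracts every commuting pair with exponents $\alpha$ and type bounded by $B$. Near $\Lambda^\alpha$, the operator $\cR=R^m$ is compact and analytic, and it depends analytically on $\alpha$. The set $\Lambda^\alpha$ is uniformly hyperbolic for $\cR$, and its unstable bundle has dimension $N$.
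\end{theorem}

\begin{theorem}[{\bf Horseshoe}]\label{main2}
The code is a homeomorphism from the space of two-sided $R$-orbits in $\Lambda^\alpha$ onto $\Sigma_B$. The orbit with a given code depends analytically on $\alpha$. A commuting pair sufficiently close to $F\in\Lambda^\alpha$ lies on the local stable manifold of $F$ if and only if it has the same forward code as $F$.
\end{theorem}

An analytic family $F_t$, $t\in\RR^N$, of commuting pairs or circle maps is \emph{transversal} at a parameter of bounded type if no non-zero parameter direction there has a bounded forward orbit under $D\cR$.

\begin{theorem}[{\bf Universality}]\label{main3}
Let $\sigma\in\Sigma_B$ have period $p$. There is a real-analytic function $\Delta_\sigma>1$ on $(1,\infty)^N$ with the following property. Let $F_t$ be a family with exponents $\alpha$, transversal at $t=0$, such that the code of $F_0$ is eventually $\sigma$. Let $D_k$ be the set of $t$ in a sufficiently small ball around $0$ for which $F_t$ and $F_0$ have the same first $kp$ symbols. Then
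\[
\operatorname{vol}(D_k)\asymp\Delta_\sigma(\alpha)^{-k}.
\]
The standard family realizes every signature of bounded type, and it is transversal at every parameter of bounded type.
\end{theorem}

Our starting point is an idea of Gorbovickis and Yampolsky \cite{GY1}: if renormalization acts on factorizations rather than on maps, the exponent becomes an analytic parameter. They used it to prove hyperbolicity for $N=1$ and exponents near odd integers. We use it to continue the horseshoe from $(3,\dots,3)$ through all of $(1,\infty)^N$. Factorizations were used earlier by Martens \cite{Mar}. Imposing commutation only on finite jets follows Gaidashev and Yampolsky \cite{GaY}.

A global continuation requires a reason why hyperbolicity cannot be lost. The reason is an inequality: pushing a vector field forward by $q_a$ strictly increases its $H^{3/2}$ energy, for every real $a>1$. This energy is the Weil--Petersson form \cite{NV}. The inequality identifies the stable vectors with the solvable instances of the linearized conjugacy equation, and it shows that this equation has exactly $N$ obstructions. The passage from bounded tangent orbits to hyperbolicity goes back to Ma\~n\'e \cite{Ma}. Smania \cite{Sm} used a similar scheme, with complex methods, for multimodal maps.

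In \S\ref{sec:prelim} we introduce pairs and their combinatorics, and in \S\ref{sec:op} we construct $\cR$. The energy inequality is proved in \S\ref{sec:energy}. Theorem~\ref{main1} is proved in \S\ref{sec:hyp}, and Theorems~\ref{main2} and~\ref{main3} in \S\ref{sec:global}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Pairs}

\begin{definition}
Take closed intervals $J_0,\dots,J_{N-1}$, each in its own copy of $\RR$ and containing $0$ in its interior. Cut $J_0$ at $0$ into $J^-$ and $J^+$. A \emph{pair} $F$ with exponents $\alpha$ consists of two chains of homeomorphisms
\[
J^+\to J_{i_1}\to\dots\to J_{i_k}\to[\min J_0,d],\qquad
J^-\to J_{j_1}\to\dots\to J_{j_l}\to[d,\max J_0],
\]
where $0<d<\max J_0$. The two lists of indices, possibly empty, partition $\{1,\dots,N-1\}$ and form the \emph{pattern} of $F$. An arrow starting in $J_i$ has the form $\psi\circ q_{\alpha_i}$, where $\psi$ is an increasing analytic diffeomorphism of closed intervals. Pairs that differ by linear rescalings of the $N$ lines are identified. We normalize them by $|J_i|=1$.
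\end{definition}

Let $\eta$ and $\xi$ be the compositions of the two chains. Together they form the return map $f$ of $J_0$. Put $c_0=0$, and let $c_i\in J_0$ be the point that its chain sends to $0\in J_i$.

Near $0$ we have $\eta=\Psi_+\circ q_{\alpha_0}$ and $\xi=\Psi_-\circ q_{\alpha_0}$ with invertible analytic germs $\Psi_\pm$. Gluing the ends of $J_0$ by $\Psi_-\circ\Psi_+^{-1}$ gives an analytic circle $\TT_F$, on which $f$ is a homeomorph. The glued point is $f(c_0)$. The regularity of $f$ at that point is measured by the germ
\[
\kappa=(\xi\circ\Psi_+)^{-1}\circ\eta\circ\Psi_- ,\qquad \kappa(0)=0.
\]
The pair is \emph{commuting} if $\kappa=\mathrm{id}$. If moreover the $c_i$ are distinct, then $f$ is an analytic multicritical circle map, and $z_i$ is the part of the chain that precedes $J_i$.

Gluing complex neighborhoods embeds $\TT_F$ in a symmetric annulus. By uniformizing this annulus we identify $\TT_F$ with $\TT$. The identification is holomorphic in a complex neighborhood of $J_0$.

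\subsection{Renormalization}

Suppose $\eta^{a+1}(\xi(0))<0<\eta^a(\xi(0))$. We call $a$ the \emph{height}, and put $J_0'=[\eta(0),\eta^a(\xi(0))]$. The iterates of the two halves of $J'_0$ before their return tile all the $J_i$; we call them \emph{floors}. Suppose that for each $i\ge1$ the point $0\in J_i$ is interior to a floor $J_i'$. The first return map of $F$ to $\bigsqcup J_i'$, reflected and normalized, is a pair $RF$.

The \emph{symbol} of $F$ records its pattern, its height, and the numbers of the floors $J_i'$. It is locally constant, and it determines the pattern of $RF$. We write $J_i^n$ for the intervals of $R^nF$ before rescaling. The new chains compose to $\eta^a\circ\xi$ and $\eta$. Hence $R$ replaces $\kappa$ by a linear conjugate of $\kappa^{\pm1}$, the conjugacy being the rescaling of $q_{\alpha_0}(J_0')$.

For a circle map, $J_0^n$ is the union of two consecutive closest return intervals of $c_0$. For large $n$ the same construction, read in the normal charts, gives a commuting pair $R^nf$. The code of a circle map is read from such a level on.

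\subsection{Combinatorics}

Replacing lengths by the invariant measure turns an infinitely renormalizable pair into a \emph{model}, in which all arrows are translations. The model and the forward code determine each other. Let $\sep(F)$ be the least $\mu$-distance in $\TT_F$ between two of the $2N$ points $c_i$, $f(c_i)$.

\begin{definition}
A pair has \emph{type bounded by $B$} if $\sep(R^nF)\ge1/B$ for all $n\ge0$. A circle map has type bounded by $B$ if it has the signature of such a pair. The set $\Sigma_B$ consists of the codes of two-sided orbits of models of type bounded by $B$.
\end{definition}

The heights of such a pair are at most $B$. Hence the return times of $f$ to $J_0^n$ are comparable to $1/\mu(J^n_0)$. The condition is closed, because the signature is continuous at maps with irrational rotation number.

\begin{lemma}\label{lem:sep}
If both return times to $J^n_0$ exceed $k\ge0$, and $(i,k)\ne(j,0)$, then
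$\dist_\mu(f^kc_i,c_j)\ge\mu(J_0^n)\sep(R^nF)$.
\end{lemma}

\begin{proof}
The neighborhood of $c_j$ of this radius lies in one floor of level $n$, or in $J_0^n$ when $j=0$. Suppose it contains $f^kc_i$, and pull it back to $J_0^n$. Then $c_j$ becomes the $j$-th critical point of the return map, while $f^kc_i$ becomes the $i$-th critical point or its image. This contradicts the definition of $\sep(R^nF)$.
\end{proof}

Thus type bounded by $B$ implies \eqref{dioph} with $c=c(B)$. Conversely, \eqref{dioph} bounds the heights, and hence bounds $\sep(R^nf)$ from below.

\begin{lemma}\label{lem:per}
There is $B'\ge B$ such that every $\sigma\in\Sigma_B$ is a limit of periodic sequences in $\Sigma_{B'}$.
\end{lemma}

\begin{proof}
A symbol can be inverted: each model with the resulting pattern has a unique preimage with that symbol. Also, any pattern can be joined to any other by three symbols of height $N$. Indeed, after three such steps each new chain contains $N$ consecutive blocks that visit both old chains. We can place the critical points in distinct blocks, in any prescribed order.

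Close the word $\sigma_{-L}\dots\sigma_L$ with such a connection. Starting from the model of $\sigma$ at time $-L$, invert this periodic word repeatedly. A long initial word determines a model up to a small error. So there is $L_0=L_0(B)$ such that $\sep\ge1/(2B)$ whenever the next $L_0$ symbols occur consecutively in $\sigma$. For large $L$, every time is followed by such a time after at least $2$ and at most $L_0+5$ steps. Lemma~\ref{lem:sep} with $k\le1$ gives $\sep\ge1/B'$ at all times, with $B'$ independent of $L$. A limit of these backward orbits has the required periodic code.
\end{proof}

The next lemma is proved by Thurston's pullback construction.

\begin{lemma}\label{lem:real}
The standard family realizes every signature with irrational $\rho$.
\end{lemma}

\begin{proof}
Choose $b\in\RR^N$ with $\sum b_i=\rho$ such that $-(b_0+\dots+b_{i-1})$ is, modulo $1$, the prescribed value of $\mu[c_0,c_i]$. Approximate $b$ by $b'\in q^{-1}\ZZ^N$, where $q$ is prime and $\sum b_i'\notin\ZZ$. Consider the $N$-tuples of non-decreasing maps $h_i:q^{-1}\ZZ\to\RR$ with $h_i(0)=0$ and $h_i(x+1)=h_i(x)+1$. They form a compact convex set. With indices modulo $N$, the transformation
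\[
h_i\mapsto P_{\alpha_i}^{-1}\big(h_{i+1}(\cdot+b_i')-h_{i+1}(b_i')\big)
\]
has a fixed point by Brouwer's theorem. The set of gaps collapsed by $h_0$ is invariant under translation by $\sum b_i'$, so it is empty. For $t_i=h_{i+1}(b_i')$, all critical points of $f_t$ lie on one periodic orbit, in the positions prescribed by $b'$. Let $b'\to b$, and take a limit of $t$ and of the periodic measures.
\end{proof}

\subsection{Results used without proof}

Besides Yoccoz's theorem \cite{Yo} that our maps have no wandering intervals, and the real Koebe principle \cite[Ch.~IV]{MS}, we use two dynamical results.

\begin{theorem}[\cite{GY2}]\label{thm:GY}
Suppose two real-analytic multicritical circle maps have the same rotation number with bounded partial quotients. If a topological conjugacy between them matches their critical points and preserves their (odd integer) orders, then it is a $C^1$ diffeomorphism.
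\end{theorem}

We need this only for cubic critical points, and it plays no part in Theorem~\ref{main1}.

A compact invariant set of a smooth map of a Banach manifold is \emph{uniformly hyperbolic} if it carries a continuous, invariant, uniformly contracted bundle $E^s$, which over the space of two-sided orbits has a continuous, invariant, uniformly expanded complement. We use the standard theory of such sets \cite{CLP,SW}:
\begin{itemize}
\item Local stable manifolds exist, and they consist of the points whose forward orbits stay close to the given one.
\item Distinct two-sided orbits near the set separate by a definite distance at some time.
\item For each $\eps>0$, every sufficiently fine two-sided pseudo-orbit sufficiently near the set is $\eps$-shadowed by an orbit.
\end{itemize}
The shadowing orbit comes from the implicit function theorem on bounded sequences. It therefore persists under small perturbations, uniformly in the orbit, and it depends analytically on analytic parameters.

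\section{The renormalization operator}\label{sec:op}

\subsection{A priori bounds}

A \emph{compact family} is a set of commuting pairs, or of circle maps, with exponents in $A$ and type bounded by $B$, which is sequentially compact for convergence of the defining diffeomorphisms on complex neighborhoods of their intervals. A constant is \emph{universal} if it depends only on $N$, $A$ and $B$.

The first lemma is the real bound of Herman and \'Swi\k{a}tek \cite{He,Sw}; see \cite{EFG} for the multicritical case. We include the argument because we need uniformity. In this subsection, $\lesssim$ and $\asymp$ involve constants that do not depend on the compact family.

\begin{lemma}\label{lem:qs}
There is a universal $K$ such that, for every compact family and some $\delta_0>0$ depending on it, adjacent intervals of equal measure $\delta\le\delta_0$ have lengths within a factor $K$.
\end{lemma}

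\begin{proof}
By \cite{Yo} and compactness, intervals of small measure are uniformly short. For three consecutive intervals $I_1,I_2,I_3$ with union $T$ put
\[
\Cr=\frac{|I_1||I_3|}{|I_1\cup I_2||I_2\cup I_3|}.
\]
An analytic diffeomorphism multiplies $\Cr$ by $1+O(|T|^2)$. A power map does not increase $\Cr$ when $0\notin T$, since its Schwarzian is negative. In all cases it multiplies $\Cr$ by at most a universal factor. So $\Cr$ grows by a bounded factor along any orbit of short intervals with bounded intersection multiplicity.

Let $Q<Q'$ be large consecutive closest return times, and put $G=f^Q$ and $I(x)=[x,Gx]$. Choose $z$ minimizing $|I(z)|$, and set $A_j=f^{-j}I(z)$. The triple $G^{-1}A_0,A_0,GA_0$ has $\Cr\ge1/4$. Pulling it back gives $|A_{j\pm Q}|\gtrsim|A_j|$ for $0\le j\le10Q'$. Thus $|A_j|\asymp|A_{j+Q}|$ for $0\le j\le9Q'$.

Any $x$ lies in some $A_j$ with $5Q\le j\le7Q'$, and then $|I(x)|\lesssim|A_j|$. Consider the triple whose outer intervals are $I(x)$ and $G^3A_j$. Its image under $f^{j-5Q}$ has total length $\lesssim|I(z)|$, and both outer intervals of the image have length at least $|I(z)|$. The image therefore has $\Cr\gtrsim1$, whence $|I(x)|\gtrsim|A_j|$. It follows that $|I(y)|\asymp|I(x)|$ for $y\in I(x)$. Since the heights are bounded, this proves the lemma.
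\end{proof}

In particular, there is a universal $\gamma>0$ such that small nested intervals $T\subset T'$ satisfy
\begin{equation}\label{holder}
\big(\mu(T)/\mu(T')\big)^{1/\gamma}\lesssim|T|/|T'|\lesssim\big(\mu(T)/\mu(T')\big)^{\gamma}.
\end{equation}
Write $U_r$ for the complex $r$-neighborhood of $[0,1]$. To \emph{normalize} a homeomorphism between intervals is to identify both intervals affinely with $[0,1]$.

\begin{lemma}\label{lem:dist}
Fix $C\ge1$. Let $\mu(T)=\delta$ and $k\le C/\delta$. Suppose the intervals $T_j=f^jT$, $0\le j<k$, are at $\mu$-distance at least $\delta/C$ from the critical points. If $\delta$ is small enough, depending on $C$ and the compact family, then the normalizations $G_j$ of $f^j:T\to T_j$, $j\le k$, extend holomorphically to $U_{r_0}$ with $|G_j'|\asymp1$. The number $r_0>0$ and the bounds depend only on $C,N,A,B$.
\end{lemma}

\begin{proof}
Enlarge $T$ by measure $\delta/(2C)$ on both sides. The first $k$ intervals of its orbit avoid the critical points and have bounded multiplicity. The power maps have negative Schwarzian, and the total cross-ratio distortion of the other factors tends to $1$ as $\delta\to0$. By Lemma~\ref{lem:qs} and the Koebe principle, $K^{-1}\le G_j'\le K$ on $[0,1]$.

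The normalized steps $g_j$ of $f:T_j\to T_{j+1}$ are holomorphic and locally injective on a definite $U_\varrho$. Their Schwarzians there are $\lesssim(|T_j|/\dist(T_j,c_i))^2$ in a small fixed neighborhood of $c_i$. Elsewhere they are $O(|T_j|^2)$, and the sum of these terms tends to $0$ with $\delta$. By \eqref{holder}, the intervals at $\mu$-distance about $2^l\delta$ from $c_i$ contribute $\lesssim2^{-\gamma l}$ in total. Hence $\sum_j\sup_{U_\varrho}|Sg_j|\lesssim1$.

Take $r_0<\varrho/(2K)$, and suppose that $|G_i'|\le2K$ on $U_{r_0}$ for all $i<j$. Then $G_j$ is defined on $U_{r_0}$, and the chain rule gives $|SG_j|\lesssim1$. The function $y=(G_j')^{-1/2}$ solves $y''=-\frac12(SG_j)y$ and is comparable to $1$ on $[0,1]$. Consequently $y'$ is bounded on $U_{r_0}$. If $r_0$ is small, independently of $j$, we obtain $(2K)^{-1}\le|G_j'|\le2K$ there. This completes the induction.
\end{proof}

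\begin{proposition}\label{prop:beau}
There is a compact family $\cK$ of pairs such that every compact family is mapped into $\cK$ by $R^n$ for all large $n$.
\end{proposition}

\begin{proof}
Each diffeomorphism of $R^nF$ has the form $z_j\circ f^k\circ\omega_i$, where $f^k$ runs through floors that contain no critical point. The endpoints of these floors lie on the orbit of $c_0$. By \eqref{dioph}, Lemma~\ref{lem:dist} applies with a universal $C$. The maps $z_j$ and $\omega_i$ are nearly affine at this scale. So the normalized diffeomorphisms satisfy universal bounds on a universal neighborhood of $[0,1]$. By \eqref{dioph} and \eqref{holder}, the points $0$ and $d$ stay at a definite distance from each other and from the ends of their intervals. Let $\cK$ consist of all commuting pairs of type bounded by $B$ that satisfy these bounds.
\end{proof}

Let $\Lambda$ be the set of points of two-sided $R$-orbits in $\cK$, and let $\Lambda^\alpha$ be its part with exponents $\alpha$. By Proposition~\ref{prop:beau}, $\Lambda$ is compact and attracts every commuting pair of type bounded by $B$. It also contains every two-sided orbit that lies in some compact family.

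\subsection{The Banach manifold}

Fix a small $r>0$. A pair with a given pattern is specified by $\alpha$, the numbers $\max J_i$ and $d$, and its $N+1$ normalized diffeomorphisms. We take the latter in the affine Banach space of real-symmetric holomorphic functions on $U_r$ that are continuous up to the boundary and fix $0$ and $1$. Let $\bM$ be the set of such pairs with
\[
\kappa(y)=y+O(y^6),
\]
and let $\bM^\alpha$ be its fiber over $\alpha$. These five analytic equations are independent on each fiber. Indeed, the jet at $0$ of the first diffeomorphism of $\eta$ can be varied freely while its jet at $1$ is kept fixed. So $\bM$ and $\bM^\alpha$ are analytic Banach manifolds, and renormalization preserves their defining equations.

If $r$ is small, the complex orbits that define the diffeomorphisms of $R^mF$ on $U_{3r}$, for $F\in\Lambda$ and large $m$, stay within small relative distance of the floors. This follows from Lemma~\ref{lem:dist}. In particular these orbits avoid the singularities of the power maps. For large $m$ they also stay compactly inside the domains of the diffeomorphisms of $F$, and $|J_i^m|\le1/3$. Fix such an $m$ and put $\cR=R^m$.

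On a neighborhood of $\Lambda$ in $\bM$, the operator $\cR$ is given by finite compositions of holomorphic maps on compactly contained sets. It is therefore analytic, in $\alpha$ as well. Its values are bounded on $U_{2r}$, so $\cR$ and $D\cR$ are compact, uniformly near $\Lambda$.

\begin{lemma}\label{lem:comm}
A two-sided $\cR$-orbit that stays sufficiently near $\Lambda$ and has code in $\Sigma_B$ lies in $\Lambda$.
\end{lemma}

\begin{proof}
Along the orbit, the germs $\kappa^{\pm1}$ are uniformly bounded on a fixed disk and tangent to the identity. Each of them is an arbitrarily strong magnification of an earlier one, so it is the identity. Thus the orbit consists of commuting pairs, and it lies in a compact family.
\end{proof}

\section{The energy inequality}\label{sec:energy}

For a vector field $v$ we write $f_*v=(f'v)\circ f^{-1}$ and $f^*v=(v\circ f)/f'$.

\subsection{Power maps}

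For a vector field $v$ on $\RR$, let $\cE_\RR(v)$ be the Dirichlet integral of the harmonic extension of $v'$ to the upper half-plane. For compactly supported $v$ it equals $\int|\tau|^3|\hat v(\tau)|^2d\tau$. Put $u_\pm(s)=v(\pm e^s)/(\pm e^s)$, and define
\[
\cL_\RR(v)=\sum_\pm\iint_{|s-s'|\le1}\frac{|u_\pm(s)-u_\pm(s')|^2}{|s-s'|^2}\,ds\,ds'+\int|u_+-u_-|^2ds .
\]
Both forms are invariant under linear rescaling, and both vanish on linear fields. Let $a_s$ be the mean of $u_+$ on $[s,s+1]$. Comparing means on overlapping unit intervals gives
\begin{equation}\label{osc}
\sum_\pm\int_{s'}^{s'+1}|u_\pm-a_s|^2\lesssim(1+|s-s'|)\,\cL_\RR(v).
\end{equation}
Here only the part of $\cL_\RR$ within distance $2$ of the segment $[s,s']$ is needed on the right.

\begin{lemma}\label{lem:power}
Let $a>1$, and let $v$ be a $C^2$ field that is linear near $0$ and near $\infty$. Then
\[
\cE_\RR((q_a)_*v)-\cE_\RR(v)\asymp\cL_\RR(v),
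\]
uniformly for $a$ in compact subsets of $(1,\infty)$.
\end{lemma}

\begin{proof}
The logarithm maps the half-plane conformally onto a strip of height $\pi$. The boundary values of $v'$ become $u_\pm+u_\pm'$. Put $u_e=(u_++u_-)/2$ and $u_o=(u_+-u_-)/2$, and understand $\hat u$ as $\widehat{u'}/(i\tau)$. Separation of variables in the strip gives
\[
\cE_\RR(v)=2\int|\tau|^3\big(\Phi_e(|\tau|)|\hat u_e|^2+\Phi_o(|\tau|)|\hat u_o|^2\big)d\tau,
\]
where
\[
\Phi_e(\tau)=(1+\tau^{-2})\tanh\frac{\pi\tau}2,\qquad
\Phi_o(\tau)=(1+\tau^{-2})\coth\frac{\pi\tau}2 .
\]
Pushing forward by $q_a$ replaces $u_\pm(s)$ with $au_\pm(s/a)$. After a change of variable, $\cE_\RR((q_a)_*v)$ is given by the same integral with $\Phi_e(|\tau|/a)$ and $\Phi_o(|\tau|/a)$.

The function $\Phi_o$ is strictly decreasing. So is $\Phi_e$, because
\[
(\log\Phi_e)'=\frac{\pi}{\sinh\pi\tau}-\frac2{\tau(1+\tau^2)}<0 .
\]
Thus both multipliers $\tau^3(\Phi(\tau/a)-\Phi(\tau))$ are positive for $\tau>0$. At infinity both are asymptotic to $(a^2-1)\tau$. At zero the even one is asymptotic to $\frac\pi2(a-1)\tau^2$, and the odd one tends to $\frac2\pi(a^3-1)$. They are therefore comparable to $\min(\tau^2,\tau)$ and $1+\tau$, respectively. Up to constants, these are the multipliers of $\cL_\RR$.
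\end{proof}

Smooth fields vanishing near $0$ are dense among the $H^{3/2}$ fields vanishing at $0$. Hence, for compactly supported $g\in H^{3/2}$ with $g(0)=0$, we have $q_a^*g\in H^{3/2}$ and
\begin{equation}\label{line}
\cE_\RR(g)\ge\cE_\RR(q_a^*g)+c\,\cL_\RR(q_a^*g).
\end{equation}

\subsection{Circle maps}

From now on $f$ ranges over a compact family, and constants may depend on that family. Write $\|\cdot\|$ for the norm of $H^{1/2}(\TT)$. Put
\[
\cE(v)=\sum_k|2\pi k|^3|\hat v_k|^2,
\]
and let $\langle\cdot,\cdot\rangle$ be the associated bilinear form.

The operator $f_*$ is bounded on $H^{1/2}$. Indeed, $f'$ lies in $H^s$ for some $s>1/2$, so it is a multiplier, and composition with a quasisymmetric homeomorphism is bounded on $H^{1/2}$ modulo constants \cite{NS}. The $L^2$ bound is immediate.

Choose smooth functions $\tilde\chi_j$, supported in short arcs, with $\sum\tilde\chi_j^2=1$ and with $\tilde\chi_i=1$ near $f(c_i)$ for $0\le i<N$. Then the functions $\chi_j=\tilde\chi_j\circ f$ are smooth as well. Define
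\[
\cL(v)=\sum_{i<N}\cL_\RR\big((z_i)_*(\chi_iv)\big).
\]
This form is lower semicontinuous on $L^2$. Let $H_0\subset H^{3/2}(\TT)$ be the subspace of fields that vanish at all critical values. It has codimension $N$.

\begin{lemma}\label{lem:local}
The operator $f^*:H_0\to H^{3/2}$ is bounded. If $f_*v\in H_0$, then
\[
\cE(f_*v)\ge\cE(v)+c\,\cL(v)-C\|v\|^2 .
\]
\end{lemma}

\begin{proof}
Two operations change the energy only by a form bounded on $H^{1/2}$.

The first is localization. The difference $\sum\chi_j|D|^3\chi_j-|D|^3$ equals $-\frac12\sum[\chi_j,[\chi_j,|D|^3]]$, which is an operator of order one. For fields supported in a short arc, $\cE-\cE_\RR$ has a smooth kernel.

The second is a smooth change of coordinate $\omega$. Up to sign, $\cE_\RR(v)=\int v'''\,\mathsf Hv$, where $\mathsf H$ is the Hilbert transform. We have
\[
(\omega^*v)'''=(\omega')^2\,v'''\circ\omega-2(S\omega)(\omega^*v)'-(S\omega)'\,\omega^*v .
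\]
Moreover, $\mathsf H$ commutes with $\omega^*$ up to a smoothing operator, since
\[
\frac{\omega'(y)^2}{\omega'(x)(\omega(x)-\omega(y))}-\frac1{x-y}
\]
is smooth. The leading term of the integral is invariant, and the remaining terms have order at most one.

Now localize $v$ by the $\chi_j$ and $f_*v$ by the $\tilde\chi_j$, noting that $\tilde\chi_jf_*v=f_*(\chi_jv)$. In suitable charts, $f$ acts on each piece as the identity or as a power map. Apply \eqref{line} and sum over the pieces.
\end{proof}

The dynamics allows us to absorb the error term.

\begin{lemma}\label{lem:absorb}
For every $\eps>0$ there is $C_\eps$ such that all $v\in H^{1/2}$ satisfy
\[
\|v\|^2\le\eps\,\cL(v)+C_\eps\|f_*v-v\|^2 .
\]
\end{lemma}

\begin{proof}
For an interval $W$ put
\[
[v]_W^2=\frac1{|W|}\int_Wv^2+\iint_{W\times W}\frac{|v(x)-v(y)|^2}{|x-y|^2}\,dx\,dy .
\]
Let $W$ consist of the points to the right of $c_0$ at $\mu$-distance between $\delta$ and $2\delta$. Since the heights are bounded, for a suitable $C$ the intervals $W_j=f^jW$, $0\le j\le C/\delta$, have bounded multiplicity, and their middle thirds with respect to $\mu$ cover $\TT$. Thus every point lies in some $W_j$ at distance $\gtrsim|W_j|$ from its ends. Splitting the double integral that defines $\|v\|$ accordingly, we get $\|v\|^2\lesssim\sum_j[v]_{W_j}^2$.

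Only boundedly many $W_j$ come within $\mu$-distance $\delta$ of a critical point. By Lemma~\ref{lem:dist}, the normalization of $f^j|_W$ is therefore a composition of boundedly many normalized power maps and uniformly bounded diffeomorphisms. The argument that bounds $f_*$ now gives
\[
[f^j_*v]_{W_j}\lesssim\frac{|W_j|}{|W|}\,[v]_W .
\]
The field $\chi_0v$ vanishes far from $c_0$. So \eqref{osc} and \eqref{holder} give $[v]_W^2\lesssim|W|^2\log(1/\delta)\cL(v)$. They also give $\sum|W_j|^2\lesssim\delta^\gamma$. Finally, $\|v-f_*^jv\|\le C_\delta\|v-f_*v\|$ for $j\le C/\delta$. Altogether,
\[
\|v\|^2\le C'\delta^\gamma\log(1/\delta)\,\cL(v)+C'_\delta\|f_*v-v\|^2,
\]
with $C'$ independent of $\delta$. Take $\delta$ small.
\end{proof}

Combining the last two lemmas gives the main estimate.

\begin{proposition}\label{prop:energy}
If $f_*v\in H_0$, then
\[
c\big(\cL(v)+\|v\|^2\big)\le\cE(f_*v)-\cE(v)+C\|f_*v-v\|^2 .
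\]
\end{proposition}

\section{Hyperbolicity of renormalization}\label{sec:hyp}

Let $F\in\Lambda^\alpha$, and let $w$ be tangent at $F$ to a curve $F_\eps$ in $\bM^\alpha$. Write $|w|$ for its Banach norm, and put $e_n=|D\cR^nw|$. Define
\[
E^s(F)=\{w:\ \sup\nolimits_ne_n<\infty\}.
\]

\subsection{The linearized conjugacy equation}

A \emph{motion} is a family of piecewise smooth $C^5$ diffeomorphisms $H_\eps:\TT_F\to\TT_{F_\eps}$, smooth in $\eps$, with $H_0=\mathrm{id}$, such that $H_\eps$ is linear in the normal charts near each $c_i$. Its \emph{defect} is the vector field
\[
Y=\frac d{d\eps}\Big|_{\eps=0}H_\eps^{-1}\circ f_\eps\circ H_\eps\circ f^{-1}.
\]
The defect is $C^4$, because power maps conjugate linear maps to linear maps, and $f_\eps$ is $C^5$ at the glued point. To first order, two motions differ by a $C^4$ field $v$ that is linear in the normal charts near the critical points. Their defects then differ by $f_*v-v$, and $f_*v\in H_0$.

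To define the \emph{standard motion}, take $z_{i,\eps}^{-1}\circ z_i$ near $c_i$, take $f_\eps\circ H_\eps\circ f^{-1}$ near $f(c_i)$, and interpolate on $J_0$ by a partition of unity. Its defect $Y(w)$ is linear in $w$ and vanishes near the critical values. It satisfies $\|Y(w)\|_{C^4}\lesssim|w|$, uniformly on $\Lambda$.

By a \emph{solution} we mean a field $v\in H^{1/2}$ with
\begin{equation}\label{cohom}
v-f_*v=Y,\qquad\cL(v)<\infty .
\end{equation}
Its existence depends only on $w$, not on the motion. By Lemma~\ref{lem:absorb} it is unique, so it depends linearly on $Y$.

\begin{lemma}\label{lem:decay}
If $v$ is a solution for $Y(w)$, then $\sum_ne_n^2\lesssim|w|^2+\cL(v)$.
\end{lemma}

\begin{proof}
A tangent vector gives variations $\dot\psi$ of the $N+1$ unnormalized diffeomorphisms, defined up to infinitesimal rescalings of the $N$ lines. Let $|w|_0$ be the infimum of $\sum\|\dot\psi\|_{L^2}$ over these rescalings. If all $\dot\psi$ vanish, then all endpoints are stationary, because they lie on the orbit of $0\in J_0$. In that case both $w$ and the rescaling vanish. So $|\cdot|_0$ is a norm, and it depends continuously on $F$. Compactness of $D\cR$ and of $\Lambda$ gives
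\begin{equation}\label{ehrling}
e_{n+1}\le\tfrac12e_n+C\,|D\cR^{n+1}w|_0 .
\end{equation}

Let $n$ be so large that each $J_i^{nm}$ lies where $\chi_i=1$ and the motion is linear. This holds from a uniform $n$ on. In the coordinates given by the motion, the variation of $f^k$ is
\[
\Big(\sum_{l<k}f_*^lY\Big)\circ f^k=(v-f_*^kv)\circ f^k .
\]
So an arrow $\psi\circ q_{\alpha_i}$ of $\cR^nF$ that goes from the $i$-th line to the $j$-th satisfies
\[
\dot\psi=v_j\circ\psi-\psi'\cdot(q_{\alpha_i})_*v_i,\qquad v_i=(z_i)_*v .
\]
An infinitesimal rescaling subtracts an arbitrary linear field from each $v_i$. Put $\ell_{i,n}=|J_i^{nm}|$. We obtain
\[
|D\cR^nw|_0^2\lesssim\sum_i\inf_a\int_{-1}^1\Big|\frac{v_i(\ell_{i,n}x)}{\ell_{i,n}}-ax\Big|^2dx .
\]
By \eqref{osc}, the integral over $e^{-l-1}\le|x|\le e^{-l}$ is at most $C(l+1)e^{-3l}$ times the part of $\cL(v)$ within distance $l+3$ of $\log\ell_{i,n}$. Since $\ell_{i,n+1}\le\ell_{i,n}/3$, summing over $n$ and $l$ gives $\sum|D\cR^nw|_0^2\lesssim\cL(v)$. Now apply \eqref{ehrling}.
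\end{proof}

\begin{lemma}\label{lem:approx}
Let $Y$ be the defect of any motion. For large $n$ there is a motion that differs from it by a field $v_n$, and whose defect $Y_n=Y+f_*v_n-v_n$ satisfies
\[
\cE(Y_n)\lesssim e_n^2,\qquad\|Y_n\|\lesssim3^{-n}e_n,\qquad
|\langle v,Y_n\rangle|\lesssim e_n\big(\cL(v)^{1/2}+\|v\|\big)
\]
for all $v\in H^{1/2}$.
\end{lemma}

\begin{proof}
Take the standard motion of $\cR^nF_\eps$, and regard it as a motion $H_\eps$ of $J_0^{nm}$. Extend it to each floor as $f_\eps^j\circ H_\eps\circ f^{-j}$. The result is linear in every normal chart near the critical point. Every endpoint of a floor has the form $f^j(c_0)$. On both sides of such a point, the extension is obtained by transporting the linear motion near $c_0$ by the $j$-th iterate. This is because the standard motion has no defect near the critical value. So the pieces fit together to a motion of $\TT_F$.

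Its defect $Y_n$ is supported in $J_0^{nm}$, and after rescaling it equals $Y(D\cR^nw)$. The first two estimates follow by scaling.

For the third, the proof of Lemma~\ref{lem:local} allows us to replace $v$ by $\chi_0v$ and to work on the line, in the chart $z_0$. The error is $O(\|v\|\|Y_n\|)$. Rescale $J^{nm}_0$ to unit length. Then $k=|D|^3Y_n$ satisfies $|k(x)|\lesssim e_n(1+|x|)^{-4}$ and $\int xk(x)\,dx=0$. The pairing therefore equals $\int(\chi_0v-a_0x)k\,dx$. Apply \eqref{osc} on each shell $e^l\le|x|\le e^{l+1}$ and sum over $l\in\ZZ$.
\end{proof}

\begin{proposition}\label{prop:stable}
A vector $w$ lies in $E^s(F)$ if and only if \eqref{cohom} has a solution. In that case, for every motion,
\begin{equation}\label{fund}
c\big(\cL(v)+\|v\|^2\big)+\cE(Y)\le-2\langle f_*v,Y\rangle+C\|Y\|^2 .
\end{equation}
Moreover, $e_n\le C\lambda^n|w|$ on $E^s$, where $C$ and $\lambda<1$ are uniform on $\Lambda$.
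\end{proposition}

\begin{proof}
If a solution exists, then $e_n\to0$ by Lemma~\ref{lem:decay}.

Conversely, let $w\in E^s$. Proposition~\ref{prop:energy} applied to $v_n$ gives
\[
c\big(\cL(v_n)+\|v_n\|^2\big)\le2\langle v_n,Y_n-Y\rangle+\cE(Y_n-Y)+C\|Y_n-Y\|^2 .
\]
By Lemma~\ref{lem:approx}, and since $Y\in C^4$, the right side grows at most linearly in $\cL(v_n)^{1/2}+\|v_n\|$. So these quantities are bounded. A subsequence of $v_n$ converges weakly in $H^{1/2}$, and strongly in $L^2$, to a solution $v$.

It follows that $e_n\to0$. Hence all terms involving $Y_n$ vanish in the limit, and the right side tends to $-2\langle v,Y\rangle+\cE(Y)+C\|Y\|^2$. Substituting $v=f_*v+Y$ gives \eqref{fund}.

For the standard motion, \eqref{fund} implies $\cL(v)\lesssim|w|^2$. By Lemma~\ref{lem:decay}, $\sum_{n\ge0}e_n^2\le Ce_0^2$. The same holds starting from any time. So the tails $\sum_{n\ge k}e_n^2$ decrease by the factor $1-1/C$ at each step.
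\end{proof}

\subsection{The number of unstable directions}

\begin{proposition}\label{prop:index}
The space $E^s(F)$ has codimension exactly $N$.
\end{proposition}

\begin{proof}
\emph{Step 1: the codimension is at most $N$.} For $0\le z<1$ consider the operator
\[
T_z:H_0\to H^{3/2},\qquad T_zg=g-zf^*g .
\]
Lemma~\ref{lem:local} gives
\[
(1-z)\,\cE(g)^{1/2}\le\cE(T_zg)^{1/2}+C\|f^*g\|,
\]
and $f^*:H_0\to H^{1/2}$ is compact. So every $T_z$ is semi-Fredholm. Its index equals that of the inclusion $T_0$, which is $-N$.

Let $V$ be any $(N+1)$-dimensional space of tangent vectors. The operator $(g,w)\mapsto T_zg+Y(w)$ on $H_0\oplus V$ has index $1$, so it has a non-zero null vector $(g_z,w_z)$. The field $v_z=f^*g_z$ satisfies $f_*v_z=zv_z-Y(w_z)$. Therefore
\[
\cE(f_*v_z)-\cE(v_z)\le C\big(|w_z|\,\|v_z\|+|w_z|^2\big),\qquad
\|f_*v_z-v_z\|\le(1-z)\|v_z\|+C|w_z| .
\]
For $z$ near $1$, Proposition~\ref{prop:energy} gives $\cL(v_z)+\|v_z\|^2\lesssim|w_z|^2$. In particular $w_z\ne0$. Normalize $|w_z|=1$, and let $z\to1$ along a subsequence. We obtain a unit vector of $V$ for which \eqref{cohom} is solvable. Thus $V\cap E^s\ne\{0\}$.

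\emph{Step 2: the codimension is at least $N$.} Let $\mathcal P_k$ be the space of real trigonometric polynomials of degree at most $k$, and let $\Pi_k$ be the Fourier projection onto it. Given $Y\in\mathcal P_k$, compose the last arrow of each chain with the flow of $Y$. This flow commutes with the gluing, so we get a curve of commuting pairs, all defining the same circle. The curve lies in $\bM^\alpha$, provided $r$ was chosen small compared with the neighborhood on which $\TT_F$ is uniformized. The identity is a motion for this curve, and its defect is $Y$.

Fix an $N$-dimensional space $\Theta$ of trigonometric polynomials on which evaluation at the $N$ critical values is injective. Suppose that $E^s$ has codimension less than $N$. Then the fields $Y\in\mathcal P_k$ for which \eqref{cohom} is solvable form a space of dimension greater than $\dim\mathcal P_k-N$. So for every large $k$ there is $Y_k\in\mathcal P_k$ with $\|Y_k\|_{L^2}=1$ whose solution $v_k$ satisfies
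\[
\theta_k:=\Pi_kf_*v_k\in\Theta .
\]
Since $\Theta$ is fixed,
\[
|\langle f_*v_k,Y_k\rangle|=|\langle\theta_k,Y_k\rangle|\lesssim\|\theta_k\|_{L^2}\lesssim\|v_k\| .
\]
Interpolation gives $\|Y_k\|^2\lesssim1+\cE(Y_k)^{1/3}$. By \eqref{fund}, the quantities $\cL(v_k)$, $\|v_k\|$ and $\cE(Y_k)$ are bounded.

Pass to $L^2$ limits $v$ and $Y$. They satisfy \eqref{cohom}, with $Y\ne0$ and $f_*v\in\Theta$. By \eqref{osc}, finiteness of $\cL(v)$ forces the smooth field $f_*v$ to vanish at each critical value. Hence $f_*v=0$. Then $v=0$ and $Y=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Everything except hyperbolicity was established in \S\ref{sec:op}. The spaces $E^s(F)$ are closed, uniformly contracted, and of codimension $N$. By their definition, $D\cR$ induces injective maps on the quotients by $E^s$. These maps are therefore invertible.

We check that $E^s$ is continuous on $\Lambda$, working in local trivializations. Let $F_k\to F$, and let $w_k\in E^s(F_k)$ be unit vectors. By compactness, any subsequence of $D\cR(F_k)w_k$ has a convergent subsequence. By uniform contraction, the limit lies in $E^s(\cR F)$. The vectors $D\cR(F)w_k$ have the same limit. Invertibility on the quotient gives $\dist(w_k,E^s(F))\to0$. Since the codimensions are equal and finite, $E^s(F_k)\to E^s(F)$.

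Choose a continuous complement to $E^s$, so that $D\cR$ becomes block triangular. If the forward orbit of $w$ is bounded in the quotient, then its $E^s$-component is bounded too, because $E^s$ is contracted. In that case $w\in E^s$. Hence every unit vector of the quotient bundle is eventually more than doubled. The set of such vectors is compact, so this happens within bounded time. Thus the quotient is uniformly expanded.

Finally, the graph transform along backward orbits is a contraction, and it produces a continuous invariant complement to $E^s$. This complement has dimension $N$ and is uniformly expanded. All constants are uniform in $\alpha\in A$.
\end{proof}

\section{The horseshoe and universality}\label{sec:global}

\subsection{Continuation in the exponents}

\begin{proposition}\label{prop:cubic}
For $\alpha=(3,\dots,3)$, every $\sigma\in\Sigma_B$ is the code of exactly one two-sided orbit in $\Lambda^\alpha$.
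\end{proposition}

\begin{proof}
\emph{Existence.} By Lemma~\ref{lem:real}, some standard map has the signature that $\sigma$ prescribes at time $-n$. These maps lie in a compact family. After a bounded number of renormalizations, the critical points lie in distinct floors. From then on the signature determines the pattern, and so the symbols agree with those of $\sigma$. Let $n\to\infty$ and use Proposition~\ref{prop:beau}.

\emph{Uniqueness.} Let $(F_n)$ and $(G_n)$ be two-sided $\cR$-orbits with the same code. By Theorem~\ref{thm:GY}, their circle maps are $C^1$ conjugate. The magnifications of the conjugacy in the normal charts converge to linear maps. By compactness of $\Lambda$, this gives
\begin{equation}\label{asym}
\dist(F_n,G_n)\to0\qquad(n\to+\infty).
\end{equation}
The set of limit points of $(F_n,G_n)$ as $n\to-\infty$ is closed and invariant. By \eqref{asym} it meets the diagonal. So $\liminf_{n\to-\infty}\dist(F_n,G_n)=0$ as well.

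We now work with the bound $B'$ of Lemma~\ref{lem:per} and the corresponding operator $\cR$. Let $\sigma^L\to\sigma$ be periodic. The orbits with code $\sigma^L$ form a non-empty compact set that is invariant under a power of $\cR$. So one of them, $(G^L_n)$, is recurrent. After passing to a subsequence, these orbits converge to an orbit $(G_n)$ with code $\sigma$. We show that any orbit $(F_n)$ with code $\sigma$ equals $(G_n)$.

Fix $\eps>0$, and let $\delta>0$ be much smaller. Choose times $n_-<0<n_+$ at which $F_n$ and $G_n$ are $\delta$-close. For large $L$, recurrence gives infinitely many disjoint future time intervals on which $G^L$ follows $(G_n)_{n_-\le n\le n_+}$ within $\delta$. On each of them, replace $G^L$ by $(F_n)_{n_-\le n\le n_+}$. The result is a pseudo-orbit with errors $O(\delta)$ and code $\sigma^L$. It is $\eps$-shadowed by an orbit with the same code, and that orbit lies in the attractor by Lemma~\ref{lem:comm}. By \eqref{asym} it is asymptotic to $G^L$. Hence $\dist(F_0,G_0)\le\eps+\delta$.

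Since $\eps$ is arbitrary, $F_0=G_0$. The same argument applies at every time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Fix $\sigma\in\Sigma_B$, and let $X_\alpha$ be the set of orbits in $\Lambda^\alpha$ with code $\sigma$. Hyperbolicity is uniform on $\Lambda$. So if $|\alpha-\alpha'|$ is smaller than a uniform constant, each orbit in $X_\alpha$ has a uniformly close continuation with exponents $\alpha'$. The continuation has the same code, and it belongs to $X_{\alpha'}$ by Lemma~\ref{lem:comm}. Distinct orbits have distinct continuations, since they separate by a definite distance. By symmetry, $X_\alpha$ and $X_{\alpha'}$ have the same cardinality.

The cube $A$ is connected, so this cardinality is $1$ by Proposition~\ref{prop:cubic}. The code is thus a continuous bijection between compact spaces, and hence a homeomorphism. The continuation is analytic in $\alpha$.

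Points of a local stable manifold have the same forward code, because symbols are locally constant. Suppose the converse fails. Then there are commuting pairs $G^k\to F$ with the forward code of $F$, whose orbits first move a fixed small distance away from the orbit of $F$ at times $n_k\to\infty$. Shift time by $n_k$ and pass to the limit, using Proposition~\ref{prop:beau}. We obtain two distinct orbits in $\Lambda^\alpha$ with the same code, a contradiction.
\end{proof}

\subsection{Proof of Universality (Theorem~\ref{main3})}

By Theorem~\ref{main2}, the code $\sigma$ determines a fixed point $F_*$ of $\cR^p$. Put
\[
\Delta_\sigma(\alpha)=\big|\det D\cR^p(F_*)|_{E^u}\big|^{1/m}>1 .
\]
The unstable spectrum is separated from the rest of the spectrum, so $\Delta_\sigma$ is analytic in $\alpha$.

Every limit orbit of the renormalizations of $F_0$ has code $\sigma$, up to a shift. These renormalizations therefore converge to the cycle of $F_*$. After renormalizing the family finitely many times, we may assume that it is an $N$-dimensional disk in $\bM^\alpha$ that crosses the local stable manifold of $F_*$ transversally at $t=0$.

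Let $B_k$ be the set of $t$ such that $\cR^{pj}F_t$ is $\eps$-close to $F_*$ for all $j\le k$. The sets $\cR^{pk}\{F_t:t\in B_k\}$ are graphs over neighborhoods of definite size in $E^u$. These graphs are bounded in $C^2$ and converge exponentially in $C^1$ to the unstable manifold. The inverse maps between successive graphs contract uniformly. So the Jacobians have bounded distortion, and $\operatorname{vol}(B_k)\asymp\Delta_\sigma^{-mk}$.

Clearly $B_k\subset D_{mk}$. Conversely, there is $k_0$ such that $D_{m(k+k_0)}\subset B_k$ in a small ball around $0$. Otherwise there would be parameters tending to $0$ whose orbits leave the $\eps$-neighborhood of $F_*$ and then keep the code $\sigma$ for arbitrarily long. By compactness of $\cR$, the exit points accumulate on a commuting pair other than $F_*$. This pair has a backward orbit near $F_*$. It also has the signature of $F_*$, and hence the same forward code. By Proposition~\ref{prop:beau} its orbit lies in $\Lambda^\alpha$, contradicting Theorem~\ref{main2}.

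This proves the volume estimate. The estimate shows in turn that $\Delta_\sigma$ does not depend on $A$, $r$ or $m$, once we know that transversal families exist.

It remains to treat the standard family. By Lemma~\ref{lem:real} it realizes every signature of bounded type. Suppose a direction $\dot t$ at such a parameter has a bounded forward orbit. By hyperbolicity, $e_n\to0$. The construction of Lemma~\ref{lem:approx} applies to the curve $f_{t+\eps\dot t}$. Let $V_n$ be the velocity field of the $n$-th motion in the fixed coordinate on $\TT$, and let $Y_n$ be its defect. As in Proposition~\ref{prop:stable}, the norms $\|V_n\|$ are bounded and $\cE(V_n+Y_n)-\cE(V_n)\to0$. Put
\[
V^0_n=V_n,\qquad V_n^{i+1}=(P_{\alpha_i})_*V_n^i+\dot t_i ,
\]
so that $V_n^N=V_n+Y_n$.

In the coordinate $y=\tan(\pi x/2)$, the map $P_{\alpha_i}$ is exactly $q_{\alpha_i}$, and the field $V_n^i$, for $i<N$, is linear near $0$ and $\infty$. By its M\"obius invariance \cite{NV}, the form $\cE_\RR$ in this coordinate is a constant multiple of
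\[
\cE_0(V)=\sum_k|k|(4k^2-1)|\hat V_k|^2 .
\]
This form is unchanged by rotations and by adding constant fields. It differs from a multiple of $\cE$ by a form bounded on $H^{1/2}$. Here, as throughout, $V_n^{i+1}$ is read after the rotation by $t_i$. Lemma~\ref{lem:power} now gives
\[
\sum_{i<N}\cL_\RR(V_n^i)\lesssim\cE_0(V_n+Y_n)-\cE_0(V_n)\to0 .
\]
Each $V_n^i$ is invariant under $y\mapsto-1/y$, whereas the linear field $y\,\partial_y$ changes sign. By \eqref{osc}, it follows that $V_n^i\to0$ locally in $L^2$ away from $0$, for every $i<N$. The same holds for $V_n^N=V_n+Y_n$. The recursion then forces $\dot t_i=0$ for every $i$. So the standard family is transversal. \qed

\end{document}
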